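\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\grk}{\operatorname{grank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\tp}{^{\mathrm T}}
\newcommand{\Rone}{\mathbf{R_1}}
\newcommand{\Atwo}{\mathbf{A_2}}
\newcommand{\BD}{\mathbf{BD}}
\newcommand{\BT}{\mathbf{BT}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\title{Kernel tensors and Edmonds' problem\\ for matroid parity with unknown generators}
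\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give deterministic polynomial-time algorithms for two cases of Edmonds' problem, which asks for the maximum rank in a linear space $\cB$ of $n\times n$ matrices.

The first algorithm finds a matrix of maximum rank when $\cB$ is spanned by \emph{unknown} alternating matrices of rank two. This is linear matroid parity with the input given in an arbitrary basis. It contains the case of unknown rank-one generators, solved by Ivanyos, Karpinski, Qiao and Santha, and unlike that case it is not captured by the non-commutative rank. A constant number of further generators, of any rank, is allowed. The second algorithm finds a nonsingular matrix, if there is one, when $\cB$ has an unknown block triangular form with diagonal blocks of these kinds. Both work over the rationals and over finite fields with more than $n$ elements. For spaces with rank-two alternating generators, the value of the maximum rank is computed over every finite field. The method is to grow a space of tensors built from kernels and generalized inverses until it stabilizes.
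\end{abstract}

\section{Introduction}\label{sec:intro}

Edmonds' problem \cite{Edmonds} is to compute the rank of a matrix of linear forms. Let $M(n,\F)$ be the space of $n\times n$ matrices over a field $\F$. A \emph{matrix space} is a subspace $\cB=\langle B_1,\dots,B_m\rangle\le M(n,\F)$, given by a basis, and $\rk(\cB)$ is the largest rank of its members. In the terminology of \cite{IKQS}, computing $\rk(\cB)$ is the \emph{symbolic matrix rank} problem (SMR), and deciding whether $\rk(\cB)=n$ is \emph{symbolic determinant identity testing} (SDIT). The \emph{constructive} versions ask for a matrix of maximum rank and for a nonsingular matrix, respectively. Over large fields a random element solves all these problems, but derandomizing SDIT would imply circuit lower bounds \cite{KI}. Over fields of constant size they are NP-hard \cite{BFS}.

Lov\'asz \cite{Lovasz89} identified two basic tractable cases. If the $B_i$ have rank one, SMR is linear matroid intersection. If they are alternating (skew-symmetric with zero diagonal) of rank two, it is linear matroid parity, which includes matching in general graphs. The combinatorial algorithms for these problems operate on the low-rank generators, whereas $\rk(\cB)$ depends only on the space. Ivanyos, Karpinski, Qiao and Santha \cite{IKQS} removed this discrepancy in the first case: they solve the constructive SMR for a space spanned by rank-one matrices, from any basis. They also solve the constructive SDIT for spaces with an unknown triangular form. Here we treat the second case of Lov\'asz, and extend both of these results.

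For an extension field $\K$ of $\F$, let $\K\cB$ be the $\K$-span of $\cB$. Two spaces are \emph{equivalent} if one is obtained from the other by a map $B\mapsto CBD$ with $C,D$ nonsingular. Let $c\ge0$ be an integer. A matrix space $\cB$ belongs to one of the following classes if the stated condition holds for some algebraically closed $\K\supseteq\F$.
\begin{itemize}
\item $\Rone(c)$: the rank-one matrices of $\K\cB$ span a subspace of codimension at most $c$.
\item $\Atwo(c)$: the members of $\cB$ are alternating, and the rank-two matrices of $\K\cB$ span a subspace of codimension at most $c$.
\item $\BT(c)$: $\K\cB$ is equivalent to a space of block upper triangular matrices with square diagonal blocks, such that for each $j$ the space of the $j$th diagonal blocks is in $\Rone(c)$ or in $\Atwo(c)$.
\item $\BD(c)$: the same, with block diagonal matrices.
\end{itemize}
Thus $\Rone(c)\cup\Atwo(c)\subseteq\BD(c)\subseteq\BT(c)$. Different blocks may depend on each other linearly in any way. The algorithms receive only $c$ and a basis of $\cB$. They are not given the low-rank generators, the subspaces these span, or the block structure.

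\begin{theorem}\label{thm:main1}
Let $\F$ be $\Q$ or a finite field, and let $c$ be a constant. If $|\F|\ge n+1$, then the constructive SMR for $\cB\in\BD(c)$, and in particular for $\cB\in\Atwo(c)$, can be solved in deterministic polynomial time. For $\cB\in\Atwo(1)\cup\Rone(1)$, the SMR can be solved in deterministic polynomial time with no condition on $|\F|$.
\end{theorem}

\begin{theorem}\label{thm:main2}
Let $\F$ be $\Q$ or a finite field with $|\F|\ge n+1$, and let $c$ be a constant. The constructive SDIT for $\cB\in\BT(c)$ can be solved in deterministic polynomial time.
\end{theorem}

Time means bit complexity. The algorithm of Theorem~\ref{thm:main1} also runs over any infinite field, with $n^{O(c+1)}$ field operations, if it is supplied with that many distinct field elements.

The method is as follows. To a singular matrix $A$ we attach a space $\Phi(A)$ of tensors, of dimension at most $n^4$. The algorithm keeps a list of matrices of equal rank and searches near a curve through the list. It looks for a matrix of larger rank, or for one whose tensors are not in the span of those already seen. The facts about the unknown generators that matter turn out to be vanishing conditions for \emph{linear} functionals on $\Phi(A)$. Hence, once the span stops growing, all these conditions are stable under perturbation, although the algorithm cannot evaluate any of them. We then prove that stability up to second order forces maximum rank.

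\subsection{Comparison with previous works}

The two main theorems of \cite{IKQS} concern $\Rone(0)$, with an extension to $\Rone(1)$, and the subclass of $\BT(0)$ in which all blocks have size one. The \emph{double}
\[
B^{\pm}=\begin{pmatrix}0&B\\-B\tp&0\end{pmatrix}
\]
multiplies ranks by two and maps $\Rone(c)$ into $\Atwo(c)$, so the alternating case contains the rank-one case. The algorithms of \cite{IKQS} rest on \emph{singularity witnesses}, that is, subspaces $U$ with $\dim\cB(U)<\dim U$, where $\cB(U)=\sum_iB_i(U)$. For $\cB\in\Rone(0)$ an optimal witness can be computed from the output of Theorem~\ref{thm:main1} by \cite[Lemma~10]{IKQS}. In $\Atwo(0)$ witnesses need not exist: the space of all alternating $3\times3$ matrices has rank two and no witness.

The best rank bound obtainable from a witness is the non-commutative rank. It is now computable in deterministic polynomial time \cite{GGOW,IQS,HH}, which settles SMR whenever the two ranks agree. For rank-two alternating generators, however, the non-commutative rank measures \emph{fractional} matroid parity \cite{OS}. It can exceed the rank by a factor of $3/2$, and by no more \cite{Hirai}. Iwamasa \cite{Iwamasa} has recently bounded the blow-up size for spaces with low-rank generators, given or not; this too concerns the non-commutative rank. For the rank itself, Bl\"aser, Jindal and Pandey \cite{BJP} give a deterministic $(1-\varepsilon)$-approximation for all matrix spaces, in time $n^{O(1/\varepsilon)}$. The exact algorithms for linear matroid parity, from \cite{Lovasz80,GS,GI} to the recent \cite{HI}, take the generators as input. As far as we know, no exact deterministic polynomial-time algorithm was available for $\Atwo(0)$, even for SDIT over $\Q$.

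Several of our ingredients come from earlier work. Improving a matrix by small perturbations, and using information about its kernel to measure progress when the rank does not grow, is the idea of Geelen's matching algorithm \cite{Geelen}. Geelen and Iwata \cite{GI} carried the algebraic approach over to matroid parity. Their setting has known indeterminates, which can be perturbed and inspected one by one. The rank bound in Lemma~\ref{lem:cover} is of the type found in Lov\'asz's min-max theorem \cite{Lovasz80}. Expansions like those of Lemma~\ref{lem:expand} underlie the Wong sequence arguments of \cite{IKQS} and the analysis in \cite{BJP}. Interpolating a curve through a set of points is a standard device in identity testing \cite{SY}. What we add is the basis-free measure of progress $\Phi$ and the optimality criterion of Theorem~\ref{thm:stable}.

\paragraph{Organization.}
Section~\ref{sec:tensors} introduces kernel tensors and stable matrices. Section~\ref{sec:algo} presents the algorithm and derives Theorem~\ref{thm:main1} from the statement that stable matrices have maximum rank. That statement is proved in Section~\ref{sec:stable}. Section~\ref{sec:block} deals with block triangularizable spaces and proves Theorem~\ref{thm:main2}. Section~\ref{sec:concl} lists open problems.

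\section{Kernel tensors and stable matrices}\label{sec:tensors}

We write $a\wedge b=ab\tp-ba\tp$ for column vectors $a,b$. The alternating matrices of rank two are the nonzero matrices of this form. For subspaces $H,H'$, let $H\wedge H'$ be the span of all $a\wedge b$ with $a\in H$ and $b\in H'$, and let $\Lambda^2H=H\wedge H$. The \emph{generic rank} $\grk(\cB)$ is $\rk(\K\cB)$ for an infinite field $\K\supseteq\F$. It does not depend on $\K$, and it is at least $\rk(\cB)$.

\begin{definition}
For $A\in M(n,\F)$ put $\Gamma(A)=\{G\in M(n,\F): AGA\in\langle A\rangle\}$. The space of \emph{kernel tensors} of $A$ is
\[
\Phi(A)=\ker(A\tp)\otimes\Gamma(A)\otimes\ker(A)\ \le\ \F^n\otimes M(n,\F)\otimes\F^n .
\]
For a list $S$ of matrices put $\Phi(S)=\sum_{A\in S}\Phi(A)$.
\end{definition}

The space $\Phi(A)$ is computed by linear algebra, and its formation commutes with field extension. Every matrix has a generalized inverse, so $\Gamma(A)\ne0$, and $\Phi(A)\neq0$ exactly when $A$ is singular. For nonsingular $C$ and $D$, the space $\Phi(CAD)$ is the image of $\Phi(A)$ under the invertible map
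\begin{equation}\label{eq:equiv}
u\otimes G\otimes v\ \longmapsto\ (C\tp)^{-1}u\otimes D^{-1}GC^{-1}\otimes D^{-1}v .
\end{equation}

For the analysis we need kernels and generalized inverses that depend rationally on the matrix. Fix an $n\times r$ matrix $U$ over a field $\LL$. For an alternating matrix $M$ let $\delta(M)=\det(U\tp MU)$. If $\delta(M)\ne0$, put
\[
G_M=U(U\tp MU)^{-1}U\tp,\qquad P_M=I-G_MM .
\]
In this situation $\rk M\ge r$, the matrix $G_M$ is alternating, and $P_M\tp=I-MG_M$. Also $P_MU=0$, and $P_M$ is the identity on $\ker M$. If moreover $\rk M=r$, the columns of $U$ span a complement of $\ker M$, and therefore
\begin{equation}\label{eq:proj}
\im P_M=\ker M,\qquad \ker P_M\tp=\im M,\qquad MG_MM=M .
\end{equation}

Let now $A$ be alternating of rank $r$ with $\delta(A)\neq0$. Write $G=G_A$ and $P=P_A$, and abbreviate
\[
[Y_1,\dots,Y_k]=P\tp Y_1GY_2G\cdots GY_kP .
\]
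Inside a bracket, $X^{(i)}$ stands for $i$ consecutive entries equal to $X$.

\begin{lemma}\label{lem:expand}
Let $X$ be alternating and $M=A+xX$. For any matrices $Y,Y'$, the following identities hold as power series in $x$:
\begin{align*}
MP_M&=x\sum_{k\ge0}(-x)^k\,[X^{(k+1)}],\\
YP_M&=\sum_{k\ge0}(-x)^k\,Y(GX)^kP,\\
P_M\tp YG_MY'P_M&=\sum_{i,j,k\ge0}(-x)^{i+j+k}\,[X^{(i)},Y,X^{(j)},Y',X^{(k)}].
\end{align*}
\end{lemma}

\begin{proof}
Expanding $(U\tp AU+xU\tp XU)^{-1}$ gives $G_M=(I+xGX)^{-1}G$. Hence $P_M=(I+xGX)^{-1}P$. Since $(GX)\tp=XG$, the last two identities follow. For the first, $AP=0$ gives $AP_M=-xAGXP_M$, so $MP_M=x(I-AG)XP_M=xP\tp XP_M$.
\end{proof}

The next definition asks that each of these three functions, if it vanishes at $A$, should have no linear and no quadratic term there.

\begin{definition}\label{def:stable}
Let $C_1,\dots,C_p$ be alternating matrices of rank two with span $\cC$. The matrix $A$, together with $U$, is \emph{stable} for $C_1,\dots,C_p$ if the following hold for all $X\in\cC$.
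\begin{enumerate}
\item[\rm(S1)] $[X]=0$ and $[X,X]=0$.
\item[\rm(S2)] If $C_gP=0$, then $C_gGXP=0$ and $C_gGXGXP=0$.
\item[\rm(S3)] If $[C_f,C_g]=0$, then
$\sum_{i+j+k=d}[X^{(i)},C_f,X^{(j)},C_g,X^{(k)}]=0$ for $d=1$ and $d=2$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:stable}
If $A$ is stable for $C_1,\dots,C_p$, then $\rk(A+X)\le\rk A$ for all $X\in\cC$.
\end{theorem}

Here $A$ need not lie in $\cC$, and the field is arbitrary. The proof is in Section~\ref{sec:stable}.

\section{Kernel tensors and rank-two spanned matrix spaces}\label{sec:algo}

\subsection{The algorithm}

Let $B_1,\dots,B_m$ be a basis of $\cB\le M(n,\F)$, with $m\ge1$. Put
\[
N=4n\bigl((nm+1)^c+n^4\bigr),
\]
and assume for now that we have a set $\Lambda=\{\lambda_0=0,\lambda_1,\dots,\lambda_{N-1}\}$ of $N$ elements of $\F$. The set $Z$ of \emph{seeds} consists of the matrices $\sum_i\alpha_iB_i$ with all $\alpha_i\in\{\lambda_0,\dots,\lambda_n\}$ and at most $c$ of them nonzero. Thus $|Z|\le(nm+1)^c$. The set $\cX$ of \emph{directions} consists of the $B_i$ and the sums $B_i+B_j$ with $i<j$.

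Let $S$ be a list of at most $n^4$ members of $\cB$, and let $s=|Z|+|S|$. Let $\gamma_S(t)$ be the $\cB$-valued polynomial of degree less than $s$ whose values at $\lambda_0,\dots,\lambda_{s-1}$ are the members of $Z$ and of $S$. The \emph{test matrices} of $S$ are
\[
\gamma_S(\tau)+\xi X\qquad(\tau,\xi\in\Lambda,\ X\in\cX).
\]

\medskip
\noindent\textbf{Algorithm} \textsc{Closure}. Start with $r=0$ and $S=(0)$, and repeat the following round.
\begin{enumerate}
\item If a test matrix $M$ has rank greater than $r$, set $r\gets\rk M$ and $S\gets(M)$.
\item Otherwise, if a test matrix $M$ has rank $r$ and $\Phi(M)\not\subseteq\Phi(S)$, append $M$ to $S$.
\item Otherwise, return the first member of $S$.
\end{enumerate}
Each matrix is stored together with its coefficients in the basis $B_1,\dots,B_m$.

\begin{lemma}\label{lem:time}
On every input, \textsc{Closure} halts after $n^{O(c+1)}$ field operations. Over $\Q$, for constant $c$, it can be implemented in polynomial time.
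\end{lemma}

\begin{proof}
All members of $S$ have rank $r$. If $r=n$, then $|S|=1$. If $r<n$, then $|S|\le\dim\Phi(S)\le n^4$. So the test matrices are always defined, and there are at most $(n+1)n^4$ rounds. Each round performs linear algebra on at most $N^2m^2$ test matrices, and $m\le n^2$.

Over $\Q$, take $\lambda_i=i$. The Lagrange polynomials for the nodes $0,\dots,s-1$ take integer values of absolute value at most $N^s$ on $\Lambda$. Hence all coefficient vectors are integral. If $b\ge1$ bounds the coefficients of the members of $Z$ and $S$, then $sN^sb+N$ bounds those of the test matrices. So a round increases the bit length by an additive polynomial term. The spaces $\Phi(M)$ and $\Phi(S)$ can be recomputed from the matrices in each round by Gaussian elimination.
\end{proof}

\subsection{From the final list to a stable matrix}

\begin{proposition}\label{prop:correct}
Let $\K\supseteq\F$ be algebraically closed. Suppose that $\K\cB$ is equivalent to a space of block diagonal matrices in which, for each $j$, the space of the $j$th blocks is in $\Atwo(c)$. Then \textsc{Closure} returns a matrix of rank $\grk(\cB)$.
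\end{proposition}

\begin{proof}
Let $r$ and $S$ have their final values, and write $\gamma=\gamma_S$. We may assume $r<n$. The stopping rule says that
\begin{equation}\label{eq:closed}
\text{each test matrix $M$ has rank at most $r$, and $\Phi(M)\subseteq\Phi(S)$ if $\rk M=r$.}
\end{equation}
By \eqref{eq:equiv}, this property survives field extension and equivalence. So we may work over $\K$ and assume that the $B_i$ are themselves block diagonal with alternating blocks. Write $M_j$ for the $j$th block of $M$, and $\cB_j$ for the space of $j$th blocks of $\K\cB$. Let $\cC_j\le\cB_j$ be the span of the rank-two matrices in $\cB_j$, and fix a basis of $\cC_j$ consisting of such matrices. A \emph{generator} is a matrix with one of these basis elements in position $j$, for some $j$, and zeros elsewhere. Generators need not belong to $\K\cB$.

Put $\LL=\K(t)$ and $A=\gamma(t)\in\LL\cB$. The minors of $A$ of order $r+1$ have degree less than $N$ in $t$ and vanish on $\Lambda$. Hence $\rk A\le r$. Let $r_j=\rk A_j$. Each $A'\in S$ is a specialization of $A$ of rank $r$. Therefore $\rk A'_j=r_j$ for all $j$, and $\sum_jr_j=r$.

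For one $A'\in S$, the matrices $U_j$ with $r_j$ columns for which $U_j\tp A'_jU_j$ is nonsingular form a nonempty Zariski open set. Since $\K$ is infinite, we can choose $U_j$ over $\K$ that works for all $A'\in S$. Let $U$ be block diagonal with blocks $U_j$, and define $\delta$, $G_M$ and $P_M$ using $U$. Then $\delta(A')\ne0$ for $A'\in S$, and so $\delta(A)\neq0$. For block diagonal $M$, both $G_M$ and $P_M$ are block diagonal and are computed block by block. Put $G=G_A$ and $P=P_A$.

Call a test matrix $M$ \emph{regular} if $\delta(M)\ne0$. By \eqref{eq:closed}, a regular test matrix has rank exactly $r$, and $\Phi(M)\subseteq\Phi(S)$.

\medskip\noindent
\emph{Claim.} Let $\psi(M)$ be one of the functions $MP_M$, $YP_M$ and $P_M\tp YG_MY'P_M$, where $Y,Y'$ are generators. If $\psi$ vanishes at all regular test matrices, then the coefficients of $x$ and $x^2$ in $\psi(A+xX)$ vanish for every $X\in\LL\cB$.

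\smallskip
The entries of $\delta^3\psi$ are polynomials of degree at most $3r+1$ in the entries of $M$. So the entries of $\delta^4\psi$ are polynomials of degree at most $4r+1\le4n$ which vanish at all test matrices, regular or not. Let $X\in\cX$. Then $(\delta^4\psi)(\gamma(t)+xX)$ has degree at most $4n(s-1)<N$ in $t$ and at most $4n<N$ in $x$. It vanishes on $\Lambda\times\Lambda$, so it is zero. As $\delta(A)\ne0$, we get $\psi(A+xX)=0$ for $X\in\cX$. By Lemma~\ref{lem:expand}, the coefficients of $x$ and $x^2$ are a linear and a quadratic function of $X$. Such functions vanish on $\LL\cB$ once they vanish at all $B_i$ and $B_i+B_j$. This proves the claim.

\medskip
We now show that each $A_j$, together with $U_j$, is stable over $\LL$ for the chosen basis of $\cC_j$. Every element of $\LL\cC_j$ is the $j$th block of some $X\in\LL\cB$. It therefore suffices to prove the identities of Definition~\ref{def:stable} for $A$, for all $X\in\LL\cB$, and with generators in place of $C_f$ and $C_g$.

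\smallskip\noindent
\emph{Condition} (S1). By \eqref{eq:proj}, $MP_M$ vanishes at regular test matrices. The claim and Lemma~\ref{lem:expand} give $[X]=[X,X]=0$.

Each generator $Y$ agrees in its nonzero block with some $X\in\K\cB$, so we also have $P\tp YP=0$. Specializing $t$ and using \eqref{eq:proj}, we obtain
\begin{equation}\label{eq:first}
Y(\ker A')\subseteq\im A'\qquad\text{for all $A'\in S$ and all generators $Y$.}
\end{equation}

\smallskip\noindent
\emph{Condition} (S2). Suppose that $YP=0$. By specialization, $Y(\ker A')=0$ for all $A'\in S$. Thus the linear map $u\otimes H\otimes v\mapsto u\otimes H\otimes Yv$ annihilates $\Phi(S)$. It therefore annihilates $\Phi(M)$ for each regular test matrix $M$. The first two factors of $\Phi(M)$ are nonzero because $r<n$. Hence $Y(\ker M)=0$, that is, $YP_M=0$. Now apply the claim.

\smallskip\noindent
\emph{Condition} (S3). Suppose that $P\tp YGY'P=0$, and consider the linear functional
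\[
\varphi(u\otimes H\otimes v)=u\tp YHY'v .
\]
Let $A'\in S$ and $u,v\in\ker A'=\ker A'^{\,\mathrm T}$. By \eqref{eq:first} we can write $Yu=A'u'$ and $Y'v=A'v'$. If $A'HA'=\mu A'$, then
\[
\varphi(u\otimes H\otimes v)=u'^{\,\mathrm T}A'HA'v'=\mu\,u'^{\,\mathrm T}A'v'
=\mu\,\varphi(u\otimes G_{A'}\otimes v).
\]
The last expression is zero, by specializing $P\tp YGY'P=0$. So $\varphi$ annihilates $\Phi(S)$, and with it $\Phi(M)$ for every regular test matrix $M$. For such $M$ we have $G_M\in\Gamma(M)$ and $\im P_M=\ker M=\ker M\tp$. Hence $P_M\tp YG_MY'P_M=0$, and the claim applies once more.

\smallskip
Theorem~\ref{thm:stable} now shows that
\begin{equation}\label{eq:coset}
\rk(A_j+X)\le r_j\qquad\text{for all }X\in\LL\cC_j .
\end{equation}
It remains to pass from $\cC_j$ to $\cB_j$. Let $\rho_j=\rk(\cB_j)$, and let $f$ be a minor of order $\rho_j$ that is not identically zero on $\cB_j$. There are at most $c$ of the $B_i$ whose $j$th blocks span $\cB_j$ modulo $\cC_j$. The polynomial $f$ has degree at most $n$ in each of their coefficients. So there are a seed $M\in Z$ and a matrix $X\in\cC_j$ with $f(M_j+X)\ne0$. The curve $\gamma$ passes through $M$, so $f(A_j+X)\neq0$. By \eqref{eq:coset}, $\rho_j\le r_j$. Finally,
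\[
r\le\grk(\cB)\le\sum_j\rho_j\le\sum_jr_j=r. \qedhere
\]
\end{proof}

\subsection{Small fields}

The following lemma allows us to compute the rank in an extension field. It needs an argument because the rank-two generators may not be defined over $\F$.

\begin{lemma}\label{lem:small}
If $\F=\F_q$ and $\cB\in\Atwo(1)$, then $\rk(\cB)=\grk(\cB)$.
\end{lemma}

\begin{proof}
Let $\cC$ be the span of the rank-two matrices in $\K\cB$. It is invariant under raising all entries to the $q$th power. Its reduced echelon basis is therefore defined over $\F$, and $\cC=\K\cB'$ for some $\cB'\le\cB$. Write $\cB=\langle A_0\rangle+\cB'$, with $A_0=0$ if $\cB'=\cB$. Some principal Pfaffian $f$ of order $\grk(\cB)$ is not identically zero on $\K\cB$. Since $f$ is homogeneous, the polynomial $g(X)=f(A_0+X)$ on $\cC$ is nonzero. Let $g^*$ be its homogeneous part of highest degree.

Let $y_1,\dots,y_k$ be coordinates on $\cC$ for a basis of rank-two matrices, and let $x_1,\dots,x_k$ be coordinates for a basis of $\cB'$. A Pfaffian has degree at most one along a direction $a\wedge b$. So $g$ is multilinear in the $y_i$, and $g^*\notin(y_1^q,\dots,y_k^q)$. Taking $q$th powers is additive, so this ideal equals $(x_1^q,\dots,x_k^q)$. Hence $g^*$ contains a monomial in the $x_i$ with all exponents less than $q$. Reduction modulo the polynomials $x_i^q-x_i$ lowers the degree of every monomial that it changes, so this monomial survives in the reduction of $g$. As in the Combinatorial Nullstellensatz \cite{Alon}, it follows that $g$ is nonzero at some point of $\cB'$.
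\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main1}]
Let $\cB\in\BD(c)$ be nonzero, and let $\cB^\pm$ be the space of doubles. We have
\[
(CBD)^\pm=\operatorname{diag}(C,D\tp)\,B^\pm\operatorname{diag}(C\tp,D).
\]
So, after permuting rows and columns, $\K\cB^\pm$ is equivalent to a block diagonal space whose blocks are the doubles of the blocks of $\K\cB$. The double of a block in $\Rone(c)$ is in $\Atwo(c)$. The double of an alternating block $X$ becomes $\operatorname{diag}(X,X)$ after a permutation of columns. Thus Proposition~\ref{prop:correct} applies to $\cB^\pm$.

Run \textsc{Closure} on $\cB^\pm$. If $\F$ has fewer than the required $N$ elements, first pass to an extension with between $N$ and $N^2$ elements, found by exhaustive search. By Lemma~\ref{lem:time} and Proposition~\ref{prop:correct}, we obtain in polynomial time coefficients $\alpha_i$ such that $\sum_i\alpha_iB_i$ has rank $\rho=\grk(\cB)$.

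If $|\F|\ge n+1$, we move the coefficients into $\F$ by the usual rounding procedure (see \cite[proof of Theorem~1]{IKQS}). A nonvanishing minor of order $\rho$ has degree at most $n$ in $\alpha_1$. So among any $n+1$ elements of $\F$ there is one that can replace $\alpha_1$ without lowering the rank, and we find it by trial. Then we treat $\alpha_2,\dots,\alpha_m$ in the same way.

If $\F$ is any finite field and $\cB\in\Atwo(1)\cup\Rone(1)$, then $\rk(\cB)=\rho$ by Lemma~\ref{lem:small}, applied to $\cB$ or to $\cB^\pm$.
\end{proof}

\section{Stable matrices have maximum rank}\label{sec:stable}

This section proves Theorem~\ref{thm:stable}.

\paragraph{The setting.}
We keep the notation $A,r,G,P$ of Section~\ref{sec:tensors}, over a field $\LL$. Let $\omega(u,v)=u\tp Gv$. This is an alternating form on $\LL^n$, and orthogonality will always refer to it.

If the columns of a matrix $W$ form a basis of $\im A$, then $A=W\bar AW\tp$ with $\bar A$ nonsingular and alternating. From $AGA=A$ we get $W\tp GW=\bar A^{-1}$. So $\omega$ is nondegenerate on $\im A$, and an orthogonal decomposition $\im A=\bigoplus_iE_i$ expresses $A$ as a sum of elements of the spaces $\Lambda^2E_i$. If $(p_l,q_l)_l$ is a symplectic basis of $E_i$, the corresponding summand is $-\sum_lp_l\wedge q_l$.

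\begin{lemma}\label{lem:cover}
Let $H_0,H_1,\dots,H_k$ be pairwise orthogonal subspaces of $\im A$, and let $b_1,\dots,b_k\in\LL^n$. Then $\rk(A+X)\le r$ for every
\[
X\in\Lambda^2H_0+\sum_{i=1}^k\Lambda^2\bigl(H_i+\langle b_i\rangle\bigr).
\]
\end{lemma}

\begin{proof}
Write $H_i=R_i\oplus H_i'$, where $R_i$ is the radical of $\omega$ on $H_i$. The spaces $H_i'$ are nondegenerate and pairwise orthogonal. So they have even dimensions, and their sum is direct and nondegenerate. Let $E$ be the orthogonal complement of this sum in $\im A$. Then $\sum_iR_i$ is a totally isotropic subspace of $E$. Extend it to a totally isotropic $R\le E$ with $2\dim R=\dim E$. The summand of $A$ that belongs to $E$ lies in $R\wedge\LL^n$. Therefore
\[
A+X\in R\wedge\LL^n+\Lambda^2H_0'+\sum_{i=1}^k\Lambda^2\bigl(H_i'+\langle b_i\rangle\bigr).
\]
An element of $R\wedge\LL^n$ has rank at most $2\dim R$. An element of $\Lambda^2(H_i'+\langle b_i\rangle)$ has even rank at most $\dim H_i'+1$, hence rank at most $\dim H_i'$. The total is at most $\dim E+\sum_{i=0}^k\dim H_i'=r$.
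\end{proof}

We shall construct such subspaces from a stable matrix. Some identities in Definition~\ref{def:stable} are quadratic in $X$. To \emph{polarize} an identity $q(X)=0$ means to use $q(X+X')-q(X)-q(X')=0$, which is valid in every characteristic.

\paragraph{A graph on the generators.}
Assume that $A$ is stable for $C_1,\dots,C_p$. By (S1), $P\tp C_eP=0$, so $P\tp$ is not injective on the plane $\im C_e$. Call $e$ \emph{inner} if $P\tp$ vanishes on this plane. In that case $C_eP=0$ and $\im C_e\le\im A$. Otherwise call $e$ \emph{outer}, and write
\[
C_e=w_e\wedge b_e,\qquad w_e\in\im A,\qquad \kappa_e:=P\tp b_e\ne0 .
\]
For outer $e,f$ put $z_e=Gw_e$, $\omega_{ef}=\omega(w_e,w_f)$ and $\beta_{ef}=\omega(b_e,w_f)$. Since $w_e\tp P=0$, we have
\begin{equation}\label{eq:basic}
GC_eP=z_e\kappa_e\tp,\qquad P\tp C_eG=\kappa_ez_e\tp,\qquad
C_ez_f=\beta_{ef}w_e-\omega_{ef}b_e .
\end{equation}
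Write $e$ for $C_e$ inside brackets. For outer indices, \eqref{eq:basic} yields
\begin{align}
[e,f]&=\omega_{fe}\,\kappa_e\kappa_f\tp,\label{eq:two}\\
[e,f,g]&=(\beta_{fg}\omega_{fe}-\omega_{fg}\beta_{fe})\,\kappa_e\kappa_g\tp,\label{eq:three}\\
[e,f,g,h]&=-\omega(C_fz_e,\,C_gz_h)\,\kappa_e\kappa_h\tp.\label{eq:four}
\end{align}

Join two outer indices $e,f$ by an edge if $\omega_{ef}\neq0$. Polarizing (S1) gives
\[
0=[e,f]+[f,e]=\omega_{fe}\,\kappa_e\wedge\kappa_f .
\]
So $\kappa_e$ and $\kappa_f$ are proportional when $ef$ is an edge. We may rescale $b_e$, and $w_e$ inversely, without changing $C_e$ or the graph. We do this so that $\kappa_e$ is one and the same vector $\kappa_Q$ throughout each connected component $Q$. For an edge $ef$ we then have $b_e-b_f\in\ker P\tp=\im A$. Put
\begin{equation}\label{eq:u}
u_{ef}=C_ez_f+C_fz_e=\beta_{ef}w_e+\beta_{fe}w_f-\omega_{ef}(b_e-b_f).
\end{equation}

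Let $H_0$ be the sum of the planes $\im C_g$ over the inner indices $g$. For a component $Q$, let $H_Q$ be spanned by the $w_e$ with $e\in Q$ and the $u_{ef}$ for the edges $ef$ of $Q$. All these spaces lie in $\im A$. By \eqref{eq:u} and connectivity, $H_Q$ contains $b_e-b_f$ for all $e,f\in Q$. So, if $b_Q$ is any one of the vectors $b_e$ with $e\in Q$, then
\begin{equation}\label{eq:contain}
\cC\subseteq\Lambda^2H_0+\sum_Q\Lambda^2\bigl(H_Q+\langle b_Q\rangle\bigr).
\end{equation}

\begin{lemma}\label{lem:orth}
The spaces $H_0$ and $H_Q$, where $Q$ ranges over the components, are pairwise orthogonal.
\end{lemma}

\begin{proof}
\emph{Step 1: $H_0$ is orthogonal to $H_Q$.}
Let $g$ be inner. A vector $h$ is orthogonal to $\im C_g$ exactly when $C_gGh=0$. For $e\in Q$, the first identity of (S2) reads $C_gGw_e\kappa_Q\tp=0$. For an edge $ef$ of $Q$, the polarized second identity reads
\[
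0=C_gG(C_eGC_f+C_fGC_e)P=C_gGu_{ef}\kappa_Q\tp .
\]
As $\kappa_Q\neq0$, both $w_e$ and $u_{ef}$ are orthogonal to $\im C_g$.

\smallskip
Now let $Q\ne Q'$ be components. By the definition of the graph, $\omega_{eg}=0$ for $e\in Q$ and $g\in Q'$. By \eqref{eq:two}, condition (S3) applies to all such pairs.

\smallskip\noindent
\emph{Step 2: for an edge $ef$ of $Q$ and $g\in Q'$, we have $\beta_{eg}=\beta_{fg}$ and $\omega(u_{ef},w_g)=0$.}
Apply (S3) with $d=1$ to the pair $f,g$, with $X=C_e$. By \eqref{eq:three} we have $[f,g,e]=0$, and
\[
0=[e,f,g]+[f,e,g]+[f,g,e]=\omega_{ef}(\beta_{eg}-\beta_{fg})\,\kappa_Q\kappa_{Q'}\tp .
\]
Thus $\omega(b_e-b_f,w_g)=0$, and \eqref{eq:u} gives the second assertion. The same holds with $Q$ and $Q'$ interchanged.

\smallskip\noindent
\emph{Step 3: for edges $ef$ of $Q$ and $e'f'$ of $Q'$, we have $\omega(u_{ef},u_{e'f'})=0$.}
Apply (S3) with $d=2$ to the pair $f,f'$, and polarize at $C_e$ and $C_{e'}$. The result is
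\[
\sum[i,j,k,l]=0,
\]
where the sum is over the twelve orderings $(i,j,k,l)$ of $e,f,e',f'$ in which $f$ precedes $f'$. None of them has $\{i,j\}=\{e',f'\}$. Four have $\{i,j\}=\{e,f\}$. By \eqref{eq:four} and \eqref{eq:u}, these four contribute
\[
-\omega(u_{ef},u_{e'f'})\,\kappa_Q\kappa_{Q'}\tp .
\]
In the other orderings $i$ and $j$ lie in different components, and so do $k$ and $l$. Then $C_jz_i=\beta_{ji}w_j$ and $C_kz_l=\beta_{kl}w_k$, whence
\[
[i,j,k,l]=-\beta_{ji}\beta_{kl}\,\omega_{jk}\,\kappa_i\kappa_l\tp .
\]
This is zero unless $jk$ is one of the two edges, with $i$ and $l$ in the other component. In that case $(i,k,j,l)$ is also one of the twelve orderings. Step~2 gives $\beta_{ki}=\beta_{ji}$ and $\beta_{jl}=\beta_{kl}$, while $\omega_{kj}=-\omega_{jk}$. So the two terms cancel. Only the contribution of the first four orderings remains, and hence $\omega(u_{ef},u_{e'f'})=0$.

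\smallskip
Thus each spanning vector of $H_Q$ is orthogonal to each spanning vector of $H_{Q'}$.
\end{proof}

Theorem~\ref{thm:stable} follows from \eqref{eq:contain} and Lemmas~\ref{lem:cover} and~\ref{lem:orth}.

\section{Block triangularizable matrix spaces}\label{sec:block}

Deleting the off-diagonal blocks of a block triangular matrix does not change its determinant. We cannot do this for the promised block form, which is unknown. Instead we compute another block form and show that deleting its off-diagonal blocks leaves a space in $\BD(c)$.

\subsection{Composition factors}

We regard $\cB$ as a tuple of maps $B_1,\dots,B_m\colon V\to V'$ over $\K$, with $\dim V=\dim V'$. The tuple is \emph{semistable} if $\dim\cB(U)\ge\dim U$ for all $U\le V$. In a semistable tuple, $U$ is \emph{tight} if $\dim\cB(U)=\dim U$. Tight subspaces $U\le W$ define a \emph{factor}, namely the induced tuple $W/U\to\cB(W)/\cB(U)$. A nonzero-dimensional semistable tuple is \emph{simple} if its only tight subspaces are $0$ and $V$. Isomorphism of tuples means simultaneous equivalence. We use the following case of King's theory of semistable quiver representations.

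\begin{fact}[\cite{King}]\label{fact:king}
Semistable tuples form an abelian category of finite length, with subobjects given by the tight subspaces. In particular, sums and intersections of tight subspaces are tight, and factors are semistable. By the Jordan--H\"older theorem, each simple factor is isomorphic to a factor between consecutive terms of any given maximal chain of tight subspaces.
\end{fact}

\begin{lemma}\label{lem:factors}
If $\cB\in\BT(c)$ is semistable, then each of its simple factors spans a space equivalent to a member of $\Rone(c)\cup\Atwo(c)$.
\end{lemma}

\begin{proof}
The flag of the promised block triangular form consists of tight subspaces, and its factors are the diagonal blocks. By Fact~\ref{fact:king}, it suffices to treat $\cB\in\Rone(c)$ and $\cB\in\Atwo(c)$. Passing to a factor is a linear map on $\cB$ that does not increase ranks. This settles $\Rone(c)$.

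For $\cB\in\Atwo(c)$ we use induction on $\dim V$, viewing its members as maps $V\to V^*$. There is nothing to prove if $\cB$ is simple. Otherwise let $U\neq V$ be a minimal nonzero tight subspace, and put
\[
U^\circ=\{v\in V: v\tp Bu=0\text{ for all }B\in\cB,\ u\in U\}.
\]
Then $\dim U^\circ=\dim V-\dim U$, and $\cB(U^\circ)$ is contained in the annihilator $\ann(U)\le V^*$, which has the same dimension. So $U^\circ$ is tight and $\cB(U^\circ)=\ann(U)$. By minimality, $U\cap U^\circ$ is $0$ or $U$.

If $U\cap U^\circ=0$, then $\cB$ is block diagonal with respect to $V=U\oplus U^\circ$. Both blocks are in $\Atwo(c)$, and induction applies.

If $U\le U^\circ$, consider the chain $0\le U\le U^\circ\le V$. Since $\cB(U)=\ann(U^\circ)$, the middle factor is the tuple of alternating forms induced on $U^\circ/U$. It is in $\Atwo(c)$, and induction applies to it. Each $a\wedge b\in\K\cB$ vanishes on $U\times U$, so the functionals $a$ and $b$ are linearly dependent on $U$. Hence $a\wedge b$ induces a map $U\to V^*$ of rank at most one. The map $V/U^\circ\to U^*$ that it induces has the same rank. So the first and last factors are in $\Rone(c)$. Fact~\ref{fact:king} completes the proof.
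\end{proof}

\subsection{An algorithm over finite fields and the rationals}

We rely on two known algorithms.

\begin{fact}[\cite{IQS}]\label{fact:iqs}
Let $\F$ be $\Q$, or a finite field whose size is at least a certain fixed polynomial in $n$. Given $\cB\le M(n,\F)$, one can find in deterministic polynomial time either a singularity witness, or a nonsingular matrix $S\in\cB\otimes M(d,\F)$ for some $d\le n+1$.
\end{fact}

\begin{fact}[\cite{FR,Ronyai}]\label{fact:rad}
The Jacobson radical of a matrix algebra over $\Q$ or over a finite field can be computed in deterministic polynomial time.
\end{fact}

Suppose that $S\in\cB\otimes M(d,\F)$ is nonsingular. It maps $U\otimes\K^d$ injectively into $\cB(U)\otimes\K^d$ for every $U\le\K^n$, so $\cB$ is semistable. Write $S^{-1}=\sum_{p,q}T_{pq}\otimes E_{pq}$, where the $E_{pq}$ are the $d\times d$ matrix units. Let $\cT$ be the span of the $T_{pq}$, and let $\cA\le M(n,\F)$ be the unital algebra generated by the products $T_{pq}B_i$. For $d=1$, a similar passage to an algebra is used in \cite[Section~5.3]{IKQS}.

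\begin{lemma}\label{lem:tight}
A subspace $U\le\K^n$ is tight if and only if it is $\cA$-invariant.
\end{lemma}

\begin{proof}
The subspace $U$ is $\cA$-invariant exactly when $\cT(\cB(U))\subseteq U$. This is equivalent to $S^{-1}(\cB(U)\otimes\K^d)\subseteq U\otimes\K^d$. The reverse inclusion always holds. So the condition is equivalent to $\dim\cB(U)=\dim U$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main2}]
If $\F$ is too small for Fact~\ref{fact:iqs}, we work in an extension of polynomial size. At the end we round the coefficients into $\F$, as in the proof of Theorem~\ref{thm:main1}.

Apply Fact~\ref{fact:iqs}. If it gives a singularity witness, then $\cB$ has no nonsingular member. Otherwise compute $\cA$, its radical $J$, and the subspaces $U_j=J^j\F^n$ for $0\le j\le n$. Note that $U_0=\F^n$ and $U_n=0$. Over $\Q$ the bit lengths stay polynomial. Indeed, a basis of $\cA$ can be chosen among products of at most $n^2$ generators, and a basis of $U_j$ among the columns of products of $j$ basis elements of $J$.

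By Lemma~\ref{lem:tight} the $U_j$ are tight. In bases adapted to the flags $(U_j)$ and $(\cB(U_j))$, the $B_i$ are therefore block triangular with square diagonal blocks. Let $\tilde B_i$ be obtained by deleting the off-diagonal blocks, and let $\tilde\cB$ be the span of the $\tilde B_i$. The polynomials $\det(\sum_ix_i\tilde B_i)$ and $\det(\sum_ix_iB_i)$ differ by a nonzero constant factor.

We claim that $\tilde\cB\in\BD(c)$. Since $\F$ is perfect, $\K J$ is the radical of $\K\cA$. Extend the $U_j$ to $\K$, keeping their names. Then $U_j/U_{j+1}$ is a direct sum of simple $\K\cA$-modules $W_l/U_{j+1}$. By Lemma~\ref{lem:tight}, each $W_l$ is tight, and the factor defined by $U_{j+1}\le W_l$ is simple. The spaces $\cB(W_l)/\cB(U_{j+1})$ span $\cB(U_j)/\cB(U_{j+1})$. Their dimensions add up to the dimension of this space, so their sum is direct. Thus, over $\K$, the tuple $(\tilde B_i)$ is a direct sum of simple factors of $(B_i)$. The claim follows from Lemma~\ref{lem:factors}.

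Theorem~\ref{thm:main1} now provides coefficients $\alpha_i$ for which $\sum_i\alpha_i\tilde B_i$ has maximum rank in $\tilde\cB$. If this matrix is nonsingular, then so is $\sum_i\alpha_iB_i$. If it is singular, then $\cB$ has no nonsingular member.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

Linear matroid parity, like linear matroid intersection, remains in deterministic polynomial time when only the span of its generators is known. We have made no attempt to lower the exponent, which is large.

Theorem~\ref{thm:main2} cannot be extended to SMR without solving Edmonds' problem in general, because SMR for arbitrary spaces reduces to SMR for triangular ones \cite[Section~6]{IKQS}. Two other limitations may be removable. First, the subspaces of Lemma~\ref{lem:cover} occur only in the analysis, and the maximality of the output relies on the promise. We do not know how to compute, for $\cB\in\Atwo(0)$, a certificate that can be checked without the promise. Second, over fields with at most $n$ elements we compute the maximum rank, but we exhibit a matrix attaining it only over an extension. Finding one over the base field, a question raised in \cite{IKQS} for $\Rone(0)$, is left open here.

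\end{document}
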